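# L-embedded Banach spaces: Bochner spaces, ideals, and uniqueness of preduals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using the Helly theorem of Guo and Shi for random normed modules, we prove that $L^1(\mu,X)$ is L-embedded whenever $X$ is. To treat nonseparable $X$, we show that every ideal in an L-embedded space is L-embedded. This yields a Helly-type lemma for infinitely many conditions, from which we deduce that every L-embedded space is the strongly unique predual of its dual. That settles a problem of Harmand, Werner and Werner, which Pfitzner had solved for separable spaces. We also prove Pfitzner's conjecture on property (X).

## 1. Introduction

A Banach space $X$ is *L-embedded* if there is a projection $P$ of $X^{**}$ onto $X$ such that, with $Q=I-P$,
$$\|z\|=\|Pz\|+\|Qz\|\qquad(z\in X^{**}).$$
Examples include $L^1$-spaces, preduals of von Neumann algebras and of JBW\*-triples, the Hardy space $H^1$, and duals of M-embedded spaces [HWW].

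A *concrete predual* of $X^*$ is a closed subspace $Z\subset X^{**}$ for which the canonical map $X^*\to Z^*$ is a surjective isometry. We call $X$ a *strongly unique predual* if $Z=X$ is the only one.

A family $(h_i)_{i\in I}$ in $X^*$ is *wuC* if its finite subsums are uniformly bounded. In that case $\sum_i|z(h_i)|\le C\|z\|$ for all $z\in X^{**}$, and the family has a weak\* sum $\sum^*_i h_i$. Call $\varphi\in X^{**}$ *completely additive* if
$$\varphi\Big(\sum\nolimits^*_i h_i\Big)=\sum\nolimits_i\varphi(h_i)$$
for every wuC family, and *countably additive* if this holds for countable wuC families. The space $X$ has *property (X)* if every countably additive $\varphi$ lies in $X$. Godefroy and Talagrand [GT] showed that (X) implies strong uniqueness.

A closed subspace $Y\subset X$ is an *ideal* if $Y^\perp$ is the kernel of a contractive projection on $X^*$ [GKS].

### Previously known results

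**Preduals.** Harmand, Werner and Werner asked whether L-embedded spaces are unique preduals and whether they have (X) [HWW, Problem, p. 123]. Uniqueness is classical for preduals of von Neumann algebras (Dixmier, Sakai) and of JBW\*-triples (Barton–Timoney, Horn). The best general result is the following.

> **Pfitzner's theorem** [Pf]. Every separable L-embedded space has property (X).

The recent paper [ACV] still lists the result only for separable spaces. Property (X) meets a set-theoretic obstruction in general. Call a set $\Gamma$ *measurable* if there is a countably additive probability on all subsets of $\Gamma$ that vanishes on singletons. Edgar [Ed, Proposition 12] proved that $\ell^1(\Gamma)$ has (X) if and only if $\Gamma$ is not measurable. Pfitzner conjectured that this is the only obstruction [Pf, Remark 3 of the arXiv version].

**Bochner spaces.** The space $L^1(\mu,X)$ is known to be L-embedded for special classes of $X$, such as reflexive spaces and preduals of von Neumann algebras. See [HWW, Chapter IV] for background, and [Em] for the related question of complementation in the bidual. Randrianantoanina [Ran] proved that Pełczyński's property (V\*), which is weaker than being L-embedded, passes from $X$ to $L^1(\mu,X)$. I know of no earlier result giving L-embeddedness in general, even for separable $X$.

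**Ideals.** Rao [Rao] exhibited classes of spaces in which every ideal is 1-complemented. Whether every ideal in an L-embedded space is L-embedded is recorded as open in [RZ, Section 5], and is assumed as a hypothesis in [RZ, Proposition 5.1].

### New results

**Theorem A.** *If $X$ is L-embedded and $\mu$ is any positive measure, then $L^1(\mu,X)$ is L-embedded.*

**Theorem B.** *Every ideal in an L-embedded space is L-embedded and 1-complemented. A Banach space is L-embedded if and only if each of its separable subspaces is contained in a separable L-embedded subspace.*

**Theorem C.** *Let $X$ be isomorphic to a closed subspace of an L-embedded space. Then every completely additive $\varphi\in X^{**}$ belongs to $X$, and $X$ is the strongly unique predual of $X^*$.*

**Theorem D.** *A space $X$ as in Theorem C has property (X) if and only if it contains no isomorphic copy of $\ell^1(\Gamma)$ with $\Gamma$ measurable.*

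No restriction on the density and no additional set-theoretic axiom is needed.

### Method

Guo and Shi [GS] solve finitely many random linear equations under a pointwise norm bound. They stratify the probability space by rank and concatenate the solutions on the strata. In Section 2 we use their theorem to realize countably many elements of the random bidual, isometrically and fibre by fibre, inside $X^{**}$. We can then apply $P$ in each fibre, although neither $P$ nor the realization need be measurable.

Section 3 removes separability by proving Theorem B. In Section 4, Theorem B lets us solve Helly-type systems with fewer than $\operatorname{dens}X$ conditions, and a transfinite sum of solutions gives Theorem C.

Scalars are real. A complex space is L-embedded if and only if its underlying real space is [HWW, remarks after Definition III.1.1]. So the complex versions of Theorems A and C follow by restricting scalars. The proofs of Theorems B and D carry over with only notational changes.

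## 2. Bochner spaces: the separable case

In this section $X$ is separable, $(\Omega,\Sigma,\mu)$ is a probability space, and $V=L^1(\mu,X)$. As usual, $V^*$ is identified with the essentially bounded weak\*-measurable functions $g:\Omega\to X^*$. We write $|g|(\omega)=\|g(\omega)\|$.

### The random bidual

For $F\in V^{**}$ and $A\in\Sigma$, put
$$(1_AF)(g)=F(1_Ag),\qquad m_F(A)=\|1_AF\|.$$
Since $V^*$ carries an essential supremum norm, $m_F$ is finitely additive. It vanishes on null sets. Let
$$\mathcal R=\{F\in V^{**}: m_F\text{ is countably additive}\}.$$
Then $V\subset\mathcal R$. The first lemma is the familiar Yosida–Hewitt decomposition.

**Lemma 2.1.** *There is a subspace $\mathcal N$ with $V^{**}=\mathcal R\oplus_1\mathcal N$.*

*Proof.* Let $\mathcal N$ consist of those $G$ such that, for every $\varepsilon>0$, some $A$ satisfies $\mu(A)<\varepsilon$ and $m_G(\Omega\setminus A)<\varepsilon$. Both $\mathcal R$ and $\mathcal N$ are linear subspaces, because $m_{F+G}\le m_F+m_G$. For every $A$,
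$$\|F+G\|\ge\|F\|+\|G\|-2m_F(A)-2m_G(\Omega\setminus A).$$
Hence $\|F+G\|=\|F\|+\|G\|$ for $F\in\mathcal R$ and $G\in\mathcal N$.

Given $F\in V^{**}$, let $c(\delta)=\sup\{m_F(A):\mu(A)\le\delta\}$ and $c=\lim_{\delta\downarrow0}c(\delta)$. Choose sets $A_n'$ with $\mu(A_n')\le2^{-n}$ and $m_F(A_n')\to c$. The sets $A_n=\bigcup_{k\ge n}A_k'$ decrease, $\mu(A_n)\to0$, and $m_F(A_n)\to c$.

It follows that $(1_{A_n}F)$ is norm Cauchy. Its limit $G$ satisfies $1_{\Omega\setminus A_n}G=0$, so $G\in\mathcal N$. If $\mu(A)\le\delta$, then
$$m_{F-G}(A)=\lim_n m_F(A\setminus A_n)=\lim_n m_F(A\cup A_n)-c\le c(2\delta)-c.$$
The right side tends to $0$ with $\delta$, so $F-G\in\mathcal R$. ∎

For $F\in\mathcal R$ and $g\in V^*$, let $|F|$ and $\langle F,g\rangle$ be the $\mu$-densities of $m_F$ and of $A\mapsto F(1_Ag)$. For $f\in V$, these are $\|f(\omega)\|$ and $g(\omega)(f(\omega))$. Testing on subsets of $\{|g|\le t\}$, for rational $t$, gives
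$$|\langle F,g\rangle|\le|F|\,|g|\quad\text{a.e.}\tag{1}$$
If $g_k\in B_{V^*}$ and $F(g_k)\to\|F\|$, then $\int(|F|-\langle F,g_k\rangle)\,d\mu\to0$. Therefore
$$\sup_k\langle F,g_k\rangle=|F|\quad\text{a.e.}\tag{2}$$

### The random Helly theorem

The next lemma is a case of [GS, Theorem 1.5 and Corollary 3.7]. We include a short proof by stratification.

**Lemma 2.2 (Guo–Shi).** *Let $F\in\mathcal R$, $g_1,\dots,g_n\in V^*$ and $\varepsilon>0$. There is $u\in V$ such that, almost everywhere,*
$$|u|\le|F|+\varepsilon,\qquad\langle u,g_i\rangle=\langle F,g_i\rangle\quad(i\le n).$$

*Proof.* Put $\xi_i=\langle F,g_i\rangle$ and $T_\omega x=(g_i(\omega)(x))_{i\le n}$. By (1), outside one null set,
$$\Big|\sum\lambda_i\xi_i(\omega)\Big|\le|F|(\omega)\,\Big\|\sum\lambda_ig_i(\omega)\Big\|$$
for all rational, hence all real, $\lambda_i$. By the classical Helly theorem, $T_\omega x=\xi(\omega)$ has a solution of norm less than $|F|(\omega)+\varepsilon$.

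Let $(x_k)$ be dense in $X$. Partition $\Omega$ into countably many sets, on each of which $T_\omega$ maps a fixed finite (possibly empty) tuple of the $x_k$ to a basis of $T_\omega X$. The sets can be taken measurable, since this condition is expressed by countably many determinants. Let $S_\omega:T_\omega X\to X$ be the corresponding linear right inverse of $T_\omega$.

By Cramer's rule, the functions
$$v_k(\omega)=x_k+S_\omega(\xi(\omega)-T_\omega x_k)$$
are measurable. Their values at $\omega$ are dense in the solution set of $T_\omega x=\xi(\omega)$. Let $u(\omega)$ be the first $v_k(\omega)$ of norm less than $|F|(\omega)+\varepsilon$. ∎

**Proposition 2.3.** *Let $\mathcal S$ be a countable additive subgroup of $\mathcal R$. For almost every $\omega$ there is an additive map $J_\omega:\mathcal S\to X^{**}$ such that*
$$\|J_\omega F\|=|F|(\omega)\quad(F\in\mathcal S),\qquad J_\omega f=f(\omega)\quad(f\in\mathcal S\cap V).$$

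*Proof.* Choose one sequence $(g_k)$ in $B_{V^*}$ satisfying (2) for all $F\in\mathcal S$. Choose finite sets $\mathcal S_n$ increasing to $\mathcal S$.

Fix $n$. Let $C_n$ be the convex set of all maps $u:\mathcal S\to V$ such that, almost everywhere,
$$|u(F)|\le|F|+\tfrac1n,\qquad\langle u(F),g_k\rangle=\langle F,g_k\rangle\qquad(F\in\mathcal S,\ k\le n).\tag{3}$$
Let $\Delta(u)$ be the finite tuple with entries
$$u(F+G)-u(F)-u(G)\quad(F,G\in\mathcal S_n),\qquad u(f)-f\quad(f\in\mathcal S_n\cap V).$$
The map $\Delta$ is affine and takes values in a finite power of $V$.

Given a finite set $H\subset V^*$, apply Lemma 2.2 to each $F\in\mathcal S$ with the functionals $H\cup\{g_1,\dots,g_n\}$. This gives $u\in C_n$ such that $H$ annihilates every entry of $\Delta(u)$. So $0$ lies in the weak closure of the convex set $\Delta(C_n)$, and hence in its norm closure. Choose $u_n\in C_n$ such that all entries of $\Delta(u_n)$ have norm less than $2^{-n}$.

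These errors are summable. So, outside one null set, (3) holds for every $u_n$, and
$$u_n(F+G)(\omega)-u_n(F)(\omega)-u_n(G)(\omega)\to0,\qquad u_n(f)(\omega)\to f(\omega)$$
for all $F,G\in\mathcal S$ and $f\in\mathcal S\cap V$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$ and set
$$J_\omega F=w^*\text{-}\lim_{\mathcal U}u_n(F)(\omega).$$
Then $J_\omega$ is additive, $J_\omega f=f(\omega)$, and $\|J_\omega F\|\le|F|(\omega)$. Also $(J_\omega F)(g_k(\omega))=\langle F,g_k\rangle(\omega)$ for every $k$. The reverse norm inequality now follows from (2). ∎

**Proposition 2.4.** *If the separable space $X$ is L-embedded, then so is $V$.*

*Proof.* Let $D$ be a countable dense subset of $X$, regarded as a set of constant functions. Given $F\in\mathcal R$, apply Proposition 2.3 to any countable subgroup $\mathcal S$ containing $D\cup\{F\}$. Put $p(\omega)=PJ_\omega F$. Almost everywhere,
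$$|F-x|(\omega)=\|QJ_\omega F\|+\|p(\omega)-x\|\qquad(x\in D).$$
Since $D$ is dense, it follows that
$$\|p(\omega)-x\|=|F-x|(\omega)-\inf_{y\in D}|F-y|(\omega)\qquad(x\in D).\tag{4}$$

The right side of (4) is measurable and depends on neither $\mathcal S$ nor $J_\omega$. Hence $p$ is strongly measurable and is determined almost everywhere by $F$. As $\|p(\omega)\|\le|F|(\omega)$, we obtain an element $\Pi F:=p\in V$ with $\|\Pi F\|\le\|F\|$.

Using one subgroup for two given elements shows that $\Pi:\mathcal R\to V$ is additive. Being contractive, it is linear. It also fixes $V$.

Finally, take $\mathcal S$ to contain $D$, $F$ and $\Pi F$. Then $J_\omega\Pi F=(\Pi F)(\omega)=PJ_\omega F$ almost everywhere, so
$$|F|=|\Pi F|+|F-\Pi F|\quad\text{a.e.}$$
Integration gives $\mathcal R=V\oplus_1\ker\Pi$. By Lemma 2.1, $V^{**}=V\oplus_1(\ker\Pi\oplus_1\mathcal N)$. ∎

## 3. Ideals, and the proofs of Theorems A and B

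We identify $Y^{**}$ with $Y^{\perp\perp}\subset X^{**}$. If $U$ is a contractive projection on $X^*$ with kernel $Y^\perp$, then $U^*$ is a contractive projection of $X^{**}$ onto $Y^{\perp\perp}$.

**Proposition 3.1.** *Let $X$ be L-embedded, and let $Y$ and $U$ be as above. Then $P(Y^{\perp\perp})=Y$. Consequently $Y$ is L-embedded, and $PU^*|_X$ is a contractive projection onto $Y$.*

*Proof.* Let $z\in Y^{\perp\perp}$, $x=Pz$ and $r=\|z-x\|$.

Let $N$ be a convex weak\*-open neighbourhood of $z$. The convex sets $N\cap Y$ and $N\cap(x+rB_X)$ both have $z$ in their weak\* closures. No element of $X^*$ can separate them with a positive gap, so their distance is zero. Hence there is a net $(y_\alpha)$ in $Y$ with
$$y_\alpha\to z\text{ weak*},\qquad\limsup\|x-y_\alpha\|\le r.$$

Write $U^*x=v+s$, with $v\in X$ and $s\in\ker P$. Since $U^*$ fixes $Y$,
$$\|v-y_\alpha\|+\|s\|=\|U^*(x-y_\alpha)\|\le\|x-y_\alpha\|.$$
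By weak\* lower semicontinuity, $\|v-z\|+\|s\|\le r$. But $\|v-z\|=\|v-x\|+r$. Therefore $v=x$ and $s=0$, and so
$$x=U^*x\in X\cap Y^{\perp\perp}=Y.\qquad∎$$

We need a variant of the theorem of Heinrich–Mankiewicz [HM] and Sims–Yost [SY] on the existence of small ideals. The proof is a compactness argument that goes back to Lindenstrauss.

**Lemma 3.2.** *Let $X$ be any Banach space and $\lambda$ an infinite cardinal. Let $D\subset X$ and $W\subset X^*$ have cardinality at most $\lambda$, and let $\Phi\subset X^{**}$ be finite. There are a closed subspace $Y\supset D$ of density at most $\lambda$ and a contractive projection $U$ on $X^*$ with kernel $Y^\perp$ such that*
$$Uw=w\quad(w\in W),\qquad\|U^*\varphi-y\|=\|\varphi-y\|\quad(\varphi\in\Phi,\ y\in Y).\tag{5}$$

*Proof.* For $a\in X^m$ and $w\in(X^*)^k$, define the *type* of $x\in X^n$ over $(a,w)$ to consist of the function
$$(s,t)\mapsto\Big\|\sum s_ia_i+\sum t_jx_j\Big\|\quad\text{on }[-1,1]^{m+n}$$
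together with the matrix $(w_l(x_j))$. Types lie in the separable space $C([-1,1]^{m+n})\times\mathbb R^{kn}$. So, for fixed $a,w,n$, countably many tuples give a dense set of types.

Closing off in countably many steps, we obtain a $\mathbb Q$-linear subspace $D'\supset D$ and a set $W'\supset W$, both of cardinality at most $\lambda$, with these properties:

1. Over any finite tuples from $D'$ and $W'$, and for any $n$, the types of elements of $(D')^n$ are dense among the types of elements of $X^n$.
2. The set $W'\cap B_{X^*}$ norms $\varphi-y$ for all $\varphi\in\Phi$ and $y\in D'$.

Put $Y=\overline{D'}$. For finite $E\subset X$, finite $H\subset W'$ and $0<\varepsilon<1$, choose $\tau:E\to D'$ so that $(x)_{x\in E}$ and $(\tau x)_{x\in E}$ have $\varepsilon$-close types over $(E\cap D',H)$. Let $Tx$ be the weak\* limit of $\tau x$ along an ultrafilter refining the order filter on the triples $(E,H,\varepsilon)$.

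Closeness of types shows that $T:X\to Y^{\perp\perp}$ is linear and contractive, fixes $D'$ and hence $Y$, and satisfies $(Tx)(w)=w(x)$ for $w\in W'$.

Define $(Ug)(x)=(Tx)(g)$. Then $U$ is contractive, vanishes on $Y^\perp$, and satisfies $Ug-g\in Y^\perp$. So it is a projection with kernel $Y^\perp$. It fixes $W'$, and the norm identity in (5) follows from property 2. ∎

**Proof of Theorem B.** Proposition 3.1 gives the first assertion. Together with Lemma 3.2, it gives the "only if" part of the second.

Conversely, suppose every separable subspace of $X$ lies in an L-embedded subspace. Being an ideal is equivalent to having a linear norm-preserving extension operator $Y^*\to X^*$. So an ideal of $X$ is an ideal in every intermediate subspace. By Proposition 3.1, every separable ideal $Y$ of $X$ is therefore L-embedded. Write $P_Y:Y^{\perp\perp}\to Y$ for its L-projection.

Given $z\in X^{**}$, fix $x_n\in X$ with $\|z-x_n\|\to\operatorname{dist}(z,X)$. Take any separable $Y$ and any $U$ as in Lemma 3.2, with $z\in\Phi$ and all $x_n\in Y$. Put $p=P_YU^*z$. By (5),
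$$\|z-y\|=\|z-p\|+\|p-y\|\qquad(y\in Y).\tag{6}$$
Taking $y=x_n$ shows that $x_n\to p$. Thus $\pi z:=p$ does not depend on the choice of $Y$ and $U$.

One pair $(Y,U)$ can serve simultaneously for $z$, $z'$ and $z+tz'$, so $\pi$ is linear. It fixes $X$. Taking $y=0$ in (6) gives $\|z\|=\|z-\pi z\|+\|\pi z\|$. ∎

**Proof of Theorem A.** A separable subspace of $L^1(\mu,X)$ lies in some $L^1(\mu|_S,Y)$, where $S$ is $\sigma$-finite and $Y\subset X$ is separable. By Theorem B we may take $Y$ to be L-embedded.

Unless it is zero, $L^1(\mu|_S,Y)$ is isometric to $L^1(\nu,Y)$ for a probability $\nu$. It is therefore L-embedded by Proposition 2.4. By Theorem B it has a separable L-embedded subspace containing the given one. Applying Theorem B to $L^1(\mu,X)$ finishes the proof. ∎

## 4. Uniqueness of preduals

The completely additive functionals form a linear subspace of $X^{**}$ containing $X$. If $R:X\to Y$ is bounded, then $R^*$ preserves wuC families and their weak\* sums. Hence $R^{**}$ preserves complete additivity, and likewise countable additivity.

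**Proposition 4.1.** *If $X$ is L-embedded, then every completely additive $\varphi\in X^{**}$ belongs to $X$.*

*Proof.* We use induction on $\kappa=\operatorname{dens}X$. The separable case follows from Pfitzner's theorem. Let $\kappa$ be uncountable, and assume the result for all L-embedded spaces of smaller density. Replacing $\varphi$ by $Q\varphi$, we may assume that $P\varphi=0$. We must show that $\varphi=0$.

**Step 1: a Helly-type lemma.** *Let $r\in X^*$, and let $D\subset X$ and $W\subset X^*$ have cardinality less than $\kappa$. There is $h\in X^*$ such that*
$$h|_D=r|_D,\qquad\varphi(h)=0,\tag{7}$$
*and, for every $w\in W$,*
$$\max\{\|w+h\|,\|w+r-h\|\}\le\max\{\|w\|,\|w+r\|\}.\tag{8}$$

Apply Lemma 3.2 to $D$, $W\cup\{r\}$ and $\Phi=\{\varphi\}$. We obtain $Y$ and $U$ with $\operatorname{dens}Y<\kappa$. By Proposition 3.1, $Y$ is L-embedded and $R=PU^*|_X:X\to Y$ is a projection onto $Y$.

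Define operators $U_1,U_2$ on $X^*$ by
$$(U_1g)(x)=g(PU^*x),\qquad(U_2g)(x)=(QU^*x)(g).$$
Then $U_1+U_2=U$. Since $\|PU^*x\|+\|QU^*x\|\le\|x\|$,
$$\|U_1g+U_2g'\|\le\max\{\|g\|,\|g'\|\}\qquad(g,g'\in X^*).\tag{9}$$

The functional $x_0=R^{**}\varphi\in Y^{**}$ is completely additive. By the induction hypothesis, $x_0\in Y$. Since $U_1g=R^*(g|_Y)$,
$$\varphi(U_1g)=g(x_0)\qquad(g\in X^*).$$
For $g,g'\in B_{X^*}$, (9) now gives
$$g(x_0)+(U^*\varphi-x_0)(g')=\varphi(U_1g+U_2g')\le\|\varphi\|.$$
Take suprema over $g$ and $g'$, and use (5) and $P\varphi=0$:
$$\|\varphi\|\ge\|x_0\|+\|U^*\varphi-x_0\|=\|x_0\|+\|\varphi-x_0\|=2\|x_0\|+\|\varphi\|.$$
Hence $x_0=0$, and $h=U_1r$ satisfies (7).

Because $U$ fixes $r$ and each $w\in W$,
$$w+h=U_1(w+r)+U_2w,\qquad w+r-h=U_1w+U_2(w+r).$$
So (8) follows from (9).

**Step 2: summing the solutions.** This step is a transfinite version of the recursion in [Pf]. Let $(x_\alpha)_{\alpha<\kappa}$ be dense in $X$, and fix $g\in B_{X^*}$. We construct $(h_\alpha)_{\alpha<\kappa}$ in $X^*$. Write
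$$h_E=\sum_{\beta\in E}h_\beta\quad(E\text{ finite}),\qquad r_\alpha=g-\sum\nolimits^*_{\beta<\alpha}h_\beta.$$
We maintain the following conditions for $\alpha\le\kappa$:

- (i) $\|h_E\|\le1$ and $\|h_E+r_\alpha\|\le1$ for every finite $E\subset\alpha$.
- (ii) $\varphi(h_\beta)=0$ and $r_\alpha(x_\beta)=0$ for every $\beta<\alpha$.

They hold for $\alpha=0$, where $r_0=g$.

Suppose they hold at some $\alpha<\kappa$. Apply Step 1 with
$$r=r_\alpha,\qquad D=\{x_\beta:\beta\le\alpha\},\qquad W=\{h_E:E\subset\alpha\text{ finite}\},$$
and call the solution $h_\alpha$. Then $r_{\alpha+1}=r_\alpha-h_\alpha$, so (7) gives (ii) at $\alpha+1$. For finite $E\subset\alpha$, (8) gives $\|h_E+h_\alpha\|\le1$ and $\|h_E+r_{\alpha+1}\|\le1$. Also $h_E+h_\alpha+r_{\alpha+1}=h_E+r_\alpha$. This proves (i) at $\alpha+1$.

Suppose $\alpha\le\kappa$ is a limit ordinal. Every finite subset of $\alpha$ lies in some $\beta<\alpha$, so $(h_\beta)_{\beta<\alpha}$ is wuC and $r_\alpha$ is defined. By absolute summability at each point of $X$, we have $r_\beta\to r_\alpha$ weak\* as $\beta\uparrow\alpha$. Both conditions pass to this limit.

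At $\alpha=\kappa$, condition (ii) gives $r_\kappa=0$. Thus $g=\sum^*_{\alpha<\kappa}h_\alpha$, and complete additivity yields
$$\varphi(g)=\sum_{\alpha<\kappa}\varphi(h_\alpha)=0.$$
Since $g\in B_{X^*}$ was arbitrary, $\varphi=0$. ∎

The next lemma extends the Baire category argument of Godefroy and Talagrand to arbitrary index sets. Semicontinuous functions take the place of functions of the first Baire class.

**Lemma 4.2.** *Let $X$ be any Banach space and $Z\subset X^{**}$ a concrete predual of $X^*$. Then every element of $Z$ is completely additive.*

*Proof.* Let $(h_i)$ be wuC, and put
$$h=\sum\nolimits^*_i h_i,\qquad\xi(z)=\sum_i z(h_i)\quad(z\in X^{**}).$$
The functional $\xi$ is bounded and agrees with $h$ on $X$. Since $Z^*=X^*$, there is $h'\in X^*$ that agrees with $\xi$ on $Z$. It suffices to prove that $h=h'$.

On the compact space $K=(B_{X^{**}},w^*)$,
$$\xi(z)=\sum_i z(h_i)^+-\sum_i z(h_i)^-.$$
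Each of these two sums is bounded and lower semicontinuous. By Baire's theorem, each is continuous at every point of a dense $G_\delta$ set. So the points of continuity of $\xi|_K$ are dense in $K$.

Both $B_X$ and $B_Z$ are dense in $K$, because both are 1-norming for $X^*$. At each point of continuity $z$ we therefore have
$$z(h)=\xi(z)=z(h').$$
These points are dense in $K$, so $h=h'$. ∎

**Proof of Theorem C.** Let $j:X\to E$ be an isomorphic embedding into an L-embedded space. If $\varphi\in X^{**}$ is completely additive, so is $j^{**}\varphi$. By Proposition 4.1,
$$j^{**}\varphi\in E\cap j(X)^{\perp\perp}=j(X).$$
Since $j^{**}$ is injective, $\varphi\in X$.

By Lemma 4.2, every concrete predual $Z$ of $X^*$ is now contained in $X$. It is closed and separates the points of $X^*$, so $Z=X$ by the Hahn–Banach theorem. ∎

## 5. Property (X)

We use the following result of Rosenthal [Ro, Proposition 1.2 and the remark following it].

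> Let $\Gamma$ be infinite, and let $T$ be a bounded operator from $\ell^\infty(\Gamma)$ into a Banach space, with $\inf_\gamma\|Te_\gamma\|>0$. Then $T$ is bounded below on $\ell^\infty(\Gamma')$ for some $\Gamma'\subset\Gamma$ with $|\Gamma'|=|\Gamma|$.

**Proof of Theorem D.** Property (X) passes to isomorphic copies of closed subspaces, by the argument with $j^{**}$ above. So necessity follows from Edgar's theorem, stated in Section 1.

Conversely, suppose that some $\varphi\in X^{**}\setminus X$ is countably additive. By Theorem C it is not completely additive. Hence there is a wuC family $(h_i)_{i\in I}$ for which the set function
$$\nu(A)=\varphi\Big(\sum\nolimits^*_{i\in A}h_i\Big)-\sum_{i\in A}\varphi(h_i)\qquad(A\subset I)$$
is nonzero.

If the sets $A_n$ are disjoint, then $(\sum^*_{i\in A_n}h_i)_n$ is a wuC sequence with weak\* sum $\sum^*_{i\in\bigcup_n A_n}h_i$. So $\nu$ is a bounded, countably additive signed measure on all subsets of $I$. It vanishes on singletons and on all subsets of $\{i:h_i=0\}$. Hence, for some $\delta>0$, the set
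$$\Gamma=\{i:\|h_i\|\ge\delta\}$$
has positive $|\nu|$-measure. In particular, $\Gamma$ is measurable.

Define $S:X\to\ell^1(\Gamma)$ by $Sx=(h_i(x))_{i\in\Gamma}$, so that $S^*e_i=h_i$. By Rosenthal's theorem, $S^*$ is bounded below on some $\ell^\infty(\Gamma')$ with $|\Gamma'|=|\Gamma|$. Thus $x\mapsto(h_i(x))_{i\in\Gamma'}$ maps $X$ onto $\ell^1(\Gamma')$. Lifting the unit vectors to a bounded family in $X$ gives an isomorphic copy of $\ell^1(\Gamma')$ in $X$, and $\Gamma'$ is measurable. ∎

## References

- [ACV] R. J. Aliaga, M. Cúth, F. Vico, *Lipschitz-free spaces are strongly unique preduals*, arXiv:2609.24392 (2026).
- [Ed] G. A. Edgar, *An ordering for the Banach spaces*, Pacific J. Math. 108 (1983).
- [Em] G. Emmanuele, *Remarks on the complementability of spaces of Bochner integrable functions in spaces of vector measures*, Comment. Math. Univ. Carolin. 37 (1996).
- [GKS] G. Godefroy, N. J. Kalton, P. D. Saphar, *Unconditional ideals in Banach spaces*, Studia Math. 104 (1993).
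- [GS] T. Guo, G. Shi, *The algebraic structure of finitely generated $L^0(\mathcal F,K)$-modules and the Helly theorem in random normed modules*, J. Math. Anal. Appl. 381 (2011). Numbering refers to the arXiv version of 2010.
- [GT] G. Godefroy, M. Talagrand, *Classes d'espaces de Banach à prédual unique*, C. R. Acad. Sci. Paris 292 (1981).
- [HM] S. Heinrich, P. Mankiewicz, *Applications of ultrapowers to the uniform and Lipschitz classification of Banach spaces*, Studia Math. 73 (1982).
- [HWW] P. Harmand, D. Werner, W. Werner, *M-ideals in Banach Spaces and Banach Algebras*, Lecture Notes in Math. 1547, Springer, 1993.
- [Pf] H. Pfitzner, *Separable L-embedded Banach spaces are unique preduals*, Bull. London Math. Soc. 39 (2007); arXiv:math/0507354.
- [Ran] N. Randrianantoanina, *Complemented copies of $\ell^1$ and Pełczyński's property (V\*) in Bochner function spaces*, Canad. J. Math. 48 (1996).
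- [Rao] T. S. S. R. K. Rao, *On ideals in Banach spaces*, Rocky Mountain J. Math. 31 (2001).
- [Ro] H. P. Rosenthal, *On relatively disjoint families of measures, with some applications to Banach space theory*, Studia Math. 37 (1970).
- [RZ] A. Rueda Zoca, *Daugavet property and separability in Banach spaces*, arXiv:1611.09698.
- [SY] B. Sims, D. Yost, *Linear Hahn–Banach extension operators*, Proc. Edinburgh Math. Soc. 32 (1989).
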